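\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,dsfont,fullpage}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem*{quoted}{Theorem}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\one}{\mathds{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Test functions for nonlinear features]{Test functions for nonlinear features:
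Learning tame regression models and attention networks under Gaussian inputs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study regressions in which the response depends on a Gaussian vector of dimension $p$
through a fixed number of unknown polynomials of fixed degree. It has been asked which of
these models can be learned efficiently. We show that, whenever the link function is
definable in an o-minimal structure, the model can be learned to error $\eps$ in time
$F(\eps)p^{C}$, where the exponent $C$ depends neither on $\eps$ nor on the polynomials.
In particular, softmax attention networks with a fixed architecture, of any depth and with
arbitrary weights, can be learned in time polynomial in the embedding dimension. For affine
features and noiseless responses the time is $(p/\eps)^{C}$, which covers feed-forward
networks of fixed size with biases and with the usual smooth activations. The method uses
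covariances between Hermite polynomials of the predictor and test functions of the response.
The quantities $C$ and $F$ are not explicit.

\bigskip
\noindent\textbf{AMS 2020 subject classifications:} Primary 68Q32; secondary 62G08, 03C64, 60F05.

\noindent\textbf{Key words:} Nonlinear dimension reduction; Test function; Wiener chaos;
O-minimal structure; Attention network.
\end{abstract}

\maketitle

\section{Introduction}

A regression with many predictors becomes tractable when the response depends on a few
features only. In the classical theory these features are linear. Many models of current
interest are not of this kind. For instance, the scores of an attention layer are quadratic
forms, possibly of full rank, and no small linear projection of the input determines them.
This leads to the model
\begin{equation}\label{model}
Y=f(X)+\zeta,\qquad f=g(P_1,\dots,P_k),
\end{equation}
where $X\in\R^p$ and $P_1,\dots,P_k$ are unknown polynomials of degree at most $d$. The link
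$g$ and the degree $d$ are fixed, and $p$ is large. Constant polynomials are allowed, so that
the link may contain unknown parameters. Throughout the paper we require the following.

\begin{assumption}[Gaussian design]\label{gauss}
$X\sim\mathcal N(0,I_p)$. The noise $\zeta$ is independent of $X$, with $\E\zeta=0$ and
$\E\zeta^2\le1$. Its law is unknown, and it may be zero.
\end{assumption}

We say that an algorithm \emph{learns $f$ to error $\eps$} if, from independent copies of
$(X,Y)$, it returns with probability at least $0.99$ a function $\widehat f$ such that
$\E[(\widehat f(X)-f(X))^2]\le\eps$. Its \emph{cost} is the number of observations and of
operations on real numbers, including those needed to evaluate $\widehat f$ at a point.
Elementary functions, the Gaussian distribution function and singular value decompositions
(at cubic cost) are available. The general-purpose method is polynomial regression
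[\citet{kos2008}, \citet{kane2011a}]. For the links considered below it costs
$p^{\mathrm{poly}(1/\eps)}$, so the exponent of the dimension grows with the accuracy. The
methods that avoid this growth can be divided into two groups, according to the degree of the
features.

The first group deals with $d=1$, the multi-index model; see the survey of \citet{bruna2025}.
\citet{ckm2021} learn deep ReLU networks without biases. \citet{dikz2025} and \citet{dikr2025}
enlarge a subspace step by step with conditional moments, and they verify the hypothesis of
this scheme for several classes, among them positively homogeneous functions. \citet{dlb2025}
show that the sample size needed for a given link is governed by its \emph{generative leap},
which they compute for several families, including generic shallow networks. \citet{dikm2026}
use Gaussian partitions and sandwiching polynomials for classes such as Boolean functions of
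halfspaces. To our knowledge, no bound valid for all values of the weights was available for
deep networks with biases and smooth activations.

The second group deals with $d\ge2$. \citet{ndl2023}, \citet{wnl2024} and \citet{fu2025} learn
hierarchical functions under structural conditions on the features. \citet{chenli2025} learn
one multi-head attention layer under nondegeneracy conditions on its weights. The closest work
is that of \citet{dkmrt2026}. They ask which functions of a few unknown nonlinear features can
be learned efficiently under Gaussian inputs. They settle the case of an intersection of $k$
quadratic threshold functions, at cost $p^{O(k)}2^{O_k(\log^3(1/\eps))}$, by an argument that
uses the algebraic equations of the decision boundary. The level sets of a softmax network
have in general no such equations.

We answer their question, with an exponent independent of the accuracy, for every degree and
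for all tame links. Recall that a \emph{structure} is a collection of subsets of the spaces
$\R^m$ which contains the semialgebraic sets and is closed under Boolean operations, products
and projections. It is \emph{o-minimal} if its members in $\R$ are finite unions of points and
intervals [\citet{vdd1998}]. We fix an o-minimal structure and call its members
\emph{definable}. A function is definable if its graph is.

\begin{assumption}[Tame link]\label{tame}
The function $g:\R^k\to[-1,1]$ is definable.
\end{assumption}

There is an o-minimal structure in which the exponential function [\citet{wilkie1996}] and the
Gaussian distribution function [\citet{speissegger1999}] are both definable. Hence Assumption
\ref{tame} holds for any bounded function obtained by finitely many compositions of arithmetic
operations, roots, thresholds, ReLU, sigmoid, GELU and softmax. We do not require $g$ to be
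continuous, and we put no condition on the size or on the relative position of the $P_i$.
Under Assumptions \ref{gauss} and \ref{tame}, we prove that $f$ can be learned at cost
\[
F(\eps)\,p^{C}\quad\text{in general,}\qquad\qquad
(p/\eps)^{C}\quad\text{if }d=1\text{ and }\zeta=0,
\]
where $C$ and $F$ depend only on $g$ and $d$.

\bigskip
Our starting point is the test function method of \citet{portier2011}. To estimate a central
subspace, they replace inverse regression curves by the covariances $\E[X\psi(Y)]$ and
$\E[XX^T\psi(Y)]$. They let $\psi$ run through a total family, and they show under a coverage
condition that a finite subfamily already reveals the whole subspace. We follow this plan with
Hermite polynomials of degree up to some $M$ in place of $X$ and $XX^T$. As in the iterative
methods above, the test functions may also depend on the features already found. Two things
must then be proved: that one value of $M$ makes the coverage condition automatic, and that
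the size of the finite subfamily does not depend on $p$. The work has three parts:
\begin{itemize}
\item[\textbullet] Structure of Gaussian polynomials in large dimension
\item[\textbullet] Detection of a tame level set by moments of bounded order
\item[\textbullet] Exhaustivity of the test functions
\end{itemize}
They occupy sections \ref{s2}, \ref{s3} and \ref{s4} respectively. Neural networks are treated
in section \ref{s5}, and two auxiliary lemmas are proved in the appendix.

\section{Polynomials in the limit of large dimension}\label{s2}

Uniformity in $p$ will be obtained by passing to the limit along a sequence of models. This
section describes the limit. It is a qualitative form of the decompositions of
\citet{kane2017} and \citet{de2014}; see also \citet{herry2023}.

Let $\gamma$ be the standard Gaussian measure on $\R^{\N}$ and let $\cH_w$ be its Wiener chaos
of order $w$. A \emph{polynomial of degree at most $m$} is an element of
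$\cH_0\oplus\dots\oplus\cH_m$. Usual polynomials on $\R^p$ are a special case. We write
$\|\cdot\|$ for the $L^2$ norm. By hypercontractivity, all the $L^s$ norms, $1\le s<\infty$,
are equivalent on polynomials of bounded degree. For $q\in\cH_w$ and $1\le i<w$, define the
operator $A_{q,i}:\cH_{w-i}\to\cH_i$ by
\[
\E[a\,A_{q,i}b]=\E[qab],\qquad a\in\cH_i,\ b\in\cH_{w-i}.
\]
Up to a constant factor, it is the kernel of $q$ flattened into a matrix, and
$\|A_{q,i}\|_{HS}^2=\binom wi\|q\|^2$. The contractions of this kernel with itself are
multiples of the operators $A_{q,i}A_{q,i}^T$. We use two known results.

\begin{quoted}[\citet{nualart2005}, \citet{peccati2005}]
Consider finitely many sequences $(q_j)$, each one in a fixed chaos of positive order, whose
covariances converge. If $\|A_{q_j,i}A_{q_j,i}^T\|_{HS}\to0$ for each sequence and each $i$,
then the sequences converge jointly in law to a Gaussian vector.
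\end{quoted}

\begin{quoted}[\citet{kusuoka1983}; \citet{nnp2013}, Theorem 3.1]
If the polynomials $Q_1,\dots,Q_r$ are algebraically independent, then the law of
$(Q_1,\dots,Q_r)$ is absolutely continuous.
\end{quoted}

\noindent In particular, a nonzero polynomial is almost surely nonzero.

Fix a nonprincipal ultrafilter on $\N$. Limits in $j$, and the words ``for almost all $j$'',
refer to it. For each $j$, consider a probability space carrying a vector of law $\gamma$, and
possibly an independent noise. Any finite family of tight sequences of random variables has a
joint limit in law, and these limits are consistent. By Kolmogorov's theorem, there is one
probability space on which every tight sequence $(U_j)$ has a \emph{limit} $U$, with these
joint laws. Continuous operations commute with limits.

A sequence of polynomials is \emph{bounded} if its degrees and its norms are bounded. All the
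moments of such sequences converge. Let $H_w$ be the set of limits of bounded sequences of
$\cH_w$. It is isometric to the ultrapower of $\cH_w$, so it is a closed subspace of $L^2$.
The spaces $H_w$ are orthogonal, and
\[
H_iH_{i'}\subset H_0\oplus\dots\oplus H_{i+i'} .
\]
We denote by $\Pi_w$ the orthogonal projection on $\cH_w$, or on $H_w$. If the $U_j$ are
uniformly bounded variables, then $\Pi_wU$ is the limit of $\Pi_wU_j$, because both have the
same inner product with every element of $H_w$.

\begin{definition}
Let $w\ge1$. An element $q\in H_w$ is \emph{primitive} if $\E[qab]=0$ for all $1\le i<w$,
$a\in H_i$ and $b\in H_{w-i}$. The primitive elements of $H_w$ form a closed subspace, denoted
by $\cG_w$.
\end{definition}

\begin{lemma}\label{gaussian}
The elements of the spaces $\cG_w$, $w\ge1$, are jointly Gaussian and centered.
\end{lemma}
\begin{proof}
Let $q\in\cG_w$ be the limit of $(q_j)$. Take for $a_j$ and $b_j$ the top singular vectors of
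$A_{q_j,i}$. The equality $\E[qab]=0$ shows that $\|A_{q_j,i}\|_{op}\to0$. Hence
$\|A_{q_j,i}A_{q_j,i}^T\|_{HS}\le\|A_{q_j,i}\|_{op}\|A_{q_j,i}\|_{HS}\to0$. For finitely many
primitive elements, these limits, the covariances and the joint law are all attained along one
ordinary subsequence. The first theorem quoted above applies to it.
\end{proof}

We may therefore speak of polynomials in the primitive elements, in the sense of Wiener chaos.
Each such polynomial involves countably many independent Gaussian variables.

\begin{lemma}\label{generate}
Let $W_w\subset H_w$, $1\le w\le M$, be closed subspaces. Assume that for $1\le i<w\le M$,
\begin{enumerate}
\item[(i)] if $a\in W_i$ and $b\in W_{w-i}$, then $\Pi_v(ab)\in W_v$ for $1\le v\le w$;
\item[(ii)] if $q\in W_w$, $a\in H_i\ominus W_i$ and $b\in H_{w-i}$, then $\E[qab]=0$.
\end{enumerate}
Then every element of $W_w$ is a polynomial of degree at most $w$ in the elements of
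$\cG_v\cap W_v$, $v\le w$. In particular, every element of $H_w$ is a polynomial of degree at
most $w$ in the elements of $\cG_1,\dots,\cG_w$.
\end{lemma}
\begin{proof}
We use induction on $w$. The case $w=1$ is clear because $\cG_1=H_1$. Let $D$ be the closed
span of the variables $\Pi_w(ab)$, with $a\in W_i$, $b\in W_{w-i}$ and $1\le i<w$. By (i),
$D\subset W_w$. Since
\[
\Pi_w(ab)=ab-\sum_{v<w}\Pi_v(ab),
\]
the induction hypothesis and (i) show that the elements of $D$ have the required form.

Now let $q\in W_w\ominus D$, $a\in H_i$ and $b\in H_{w-i}$. By (ii), used once for each factor,
$\E[qab]$ does not change when $a$ and $b$ are replaced by their projections on $W_i$ and
$W_{w-i}$. After this replacement it equals $\E[q\,\Pi_w(ab)]=0$. Thus $q\in\cG_w\cap W_w$.
The last assertion is the case $W_w=H_w$.
\end{proof}

The law of a Gaussian polynomial need not be determined by its moments. Nevertheless, matching
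the moments of the whole vector is enough. Quantitative results of this type are due to
\citet{kane2011b} and \citet{slot2024}.

\begin{lemma}\label{matching}
Let $\mu_j\ll\gamma$ be probability measures such that
$|\E_{\mu_j}q-\E_\gamma q|\le\|q\|/j$ for every polynomial $q$ of degree at most $j$. Then a
bounded sequence $(\Phi_j)$ of polynomial vectors of fixed length has the same limit law under
$\mu_j$ as under $\gamma$.
\end{lemma}
\begin{proof}
Let $\delta>0$. By Lemma \ref{generate}, there are finitely many primitive elements
$\xi=(\xi_1,\dots,\xi_m)$ and a polynomial map $T$ such that $\E|\Phi-T(\xi)|^2\le\delta^2$.
Let $(\xi^j)$ be a bounded sequence with limit $\xi$. The polynomials $|\Phi_j-T(\xi^j)|^2$
form a bounded sequence, hence $\lim\E_{\mu_j}|\Phi_j-T(\xi^j)|^2\le\delta^2$. For the same
reason, the moments of $\xi^j$ under $\mu_j$ tend to those of $\xi$. As $\xi$ is Gaussian, the
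law of $\xi^j$ under $\mu_j$ tends to that of $\xi$. Both limit laws of $\Phi_j$ are therefore
within Wasserstein distance $\delta$ of the law of $T(\xi)$, and $\delta$ is arbitrary.
\end{proof}

\section{Detection of a tame level set}\label{s3}

In this section we show that an event $\{P\in G\}$, with $G$ definable, is correlated with a
polynomial of bounded degree unless it is trivial. The difficulty is that the law of
$P=(P_1,\dots,P_k)$ may be concentrated in an arbitrarily thin layer around the boundary of
$G$. The first lemma removes this degeneracy by a change of features. Its proof uses Lemmas
\ref{count} and \ref{tube} of the appendix.

\begin{lemma}\label{normal}
Let $G\subset\R^k$ be definable and let $d\ge1$. There are an integer $d'\ge1$ and definable
sets $G_0,\dots,G_k$, depending only on $G$ and $d$, with the following property. Let $(P^j)$
be any sequence, not necessarily bounded, of $k$-tuples of polynomials of degree at most $d$.
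Then there are an index $r$, real vectors $\theta_j$, a bounded sequence $(\Phi_j)$ of
polynomial vectors of degree at most $d'$, and a countable family $\mathcal B$ of open balls,
such that
\begin{enumerate}
\item[(a)] for almost all $j$, $\one_G(P^j)=\one_{G_r}(\theta_j,\Phi_j)$ a.s.;
\item[(b)] the limit $\Phi$ belongs a.s.\ to the union of the balls of $\mathcal B$;
\item[(c)] for each $B\in\mathcal B$ there is $c_B\in\{0,1\}$ such that, for almost all $j$,
the function $\one_{G_r}(\theta_j,\cdot)$ equals $c_B$ everywhere on $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose an integer $D\ge1$, and then an integer $N\ge1$, such that
\begin{equation}\label{choice}
\binom{D+r}{r}>(dD+1)^{r-1}\quad(1\le r\le k),\qquad
\binom{N+r+1}{r+1}>(NdD+1)^{r}\quad(0\le r\le k).
\end{equation}
This is possible because the left-hand sides have the larger degree in $D$, respectively in
$N$. Set $d'=NdD$. Let $r$ be the transcendence degree of the algebra $\R[P^j]$ for almost
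all $j$.

We first construct $r$ features which stay independent in the limit. If $r=0$, there is
nothing to construct. Otherwise, the monomials of degree at most $D$ in $P^j$ span a space
whose dimension lies between $\binom{D+r}{r}$ and $\binom{D+k}{k}$. Take an orthonormal basis
of this space for each $j$. The limits are orthonormal, and by Lemma \ref{generate} they are
polynomials of degree at most $dD$ in countably many Gaussian variables. By \eqref{choice} and
Lemma \ref{count}, their span contains $r$ algebraically independent elements
$Q=(Q_1,\dots,Q_r)$. The law of $Q$ is absolutely continuous. The same linear combinations of
the bases give a bounded sequence $(Q^j)$ with limit $Q$, whose coordinates belong to
$\R[P^j]$ and have degree at most $dD$. For almost all $j$, no nonzero polynomial of degree at
most $N$ vanishes at $Q^j$. Otherwise, after normalizing its coefficients, we would obtain in
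the limit an algebraic relation between $Q_1,\dots,Q_r$.

Next we recover $P^j$ from $Q^j$ and finitely many signs. Fix $i\le k$. The monomials of degree
at most $N$ in $(Q^j,P^j_i)$ belong to $\R[P^j]$ and have degree at most $d'$. They are
linearly dependent, since otherwise \eqref{choice} and Lemma \ref{count} would give $r+1$
algebraically independent elements of $\R[P^j]$. Among the nonzero polynomials $R(z,t)$ of
degree at most $N$ such that $R(Q^j,P_i^j)=0$, choose one, $R_i^j$, of minimal degree in $t$.
For almost all $j$ this degree is positive. Define
\[
S^j_{i,l}=(\partial_t^lR^j_i)(Q^j,P^j_i)\quad\text{if }1\le l\le\deg_tR_i^j,
\qquad S^j_{i,l}=1\quad\text{if }\deg_tR^j_i<l\le N .
\]
By minimality these polynomials are nonzero, and their degree is at most $d'$. Let $\Phi_j$
consist of $Q^j$ and of the $S^j_{i,l}/\|S^j_{i,l}\|$. Let $\theta_j$ be the list of the
coefficients of $R^j_1,\dots,R^j_k$.

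Define $G_r$ as the set of triples $(\theta,z,u)$, where $\theta$ lists the coefficients of $k$
polynomials $R_i$ of degree at most $N$, $z\in\R^r$ and $u\in\R^{kN}$, for which there is
$t\in G$ with
\begin{equation}\label{thom}
R_i(z,t_i)=0,\qquad \sign\partial_t^lR_i(z,t_i)=\sign u_{i,l}
\qquad(i\le k,\ 1\le l\le\deg_tR_i).
\end{equation}
This set is definable. By Thom's lemma [\citet{bcr1998}, section 2.5], a real root of a nonzero
univariate polynomial is determined by the signs of the derivatives at this root. Almost
surely all the $S^j_{i,l}$ are nonzero, and then $R_i^j(Q^j,\cdot)$ is a nonzero polynomial.
Hence, for $(\theta,z,u)=(\theta_j,\Phi_j)$, the only solution $t\in\R^k$ of \eqref{thom} is
$P^j$. This proves (a).

Finally, $\one_{G_r}(\theta,z,u)$ depends on $u$ only through its signs. For
$\sigma\in\{-1,1\}^{kN}$, set
\[
K_{j,\sigma}=\{z:(\theta_j,z,\sigma)\in G_r\},\qquad
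Z_\sigma=\{z:\lim\dist(z,\partial K_{j,\sigma})=0\}.
\]
The set $Z_\sigma$ is closed, and it is empty if $r=0$. Let $r\ge1$ and consider its
intersection with a unit cube. Taking a finite $\delta$-net of this intersection, we see that
it lies within distance $2\delta$ of $\partial K_{j,\sigma}$ for almost all $j$. By Lemma
\ref{tube} its volume is $O(\delta)$, so $Z_\sigma$ is negligible. Let $O$ be the open set of
the $(z,u)$ such that $z$ belongs to no $Z_\sigma$ and no coordinate of $u$ is zero. The law of
$Q$ is absolutely continuous, and the other coordinates of $\Phi$ are polynomials of norm one.
Hence $\Phi\in O$ a.s. Each point of $O$ is the center of a ball on which the signs of $u$ are
constant and on which, for almost all $j$, $z$ avoids every $\partial K_{j,\sigma}$. Such a
ball satisfies (c), and countably many of them cover $O$.
\end{proof}

\begin{theorem}\label{detect}
Let $G\subset\R^k$ be definable and let $d\ge1$. There is an integer $M_0$ such that, for every
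$k$-tuple $P$ of polynomials of degree at most $d$, the variable $I=\one_G(P)$ satisfies
\begin{equation}\label{lower}
\|(\Pi_1+\dots+\Pi_{M_0})I\|\ \ge\ \frac{1}{M_0}\min(\E I,\,1-\E I).
\end{equation}
\end{theorem}
\begin{proof}
Suppose that for each $j$ some $I_j=\one_G(P^j)$ violates \eqref{lower} with $M_0=j$. Then
$0<\E I_j<1$. For $c\in\{0,1\}$, let $\mu_j^c$ be the measure $\gamma$ conditioned on
$\{I_j=c\}$. If $q$ has degree at most $j$, then
\[
|\E_{\mu_j^c}q-\E q|=\frac{|\E[I_j(q-\E q)]|}{\gamma(I_j=c)}\le\frac{\|q\|}{j},
\]
so Lemma \ref{matching} applies to both sequences of measures. Now apply Lemma \ref{normal}.
By (b), there is $B\in\mathcal B$ with $\P(\Phi\in B)>0$. Let $c=1-c_B$. By (a) and (c),
$\mu_j^c(\Phi_j\in B)=0$ for almost all $j$. But the law of $\Phi_j$ under $\mu_j^c$ tends to
that of $\Phi$, and $B$ is open. This gives $\P(\Phi\in B)=0$, a contradiction.
\end{proof}

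\begin{remark}
Inequality \eqref{lower} remains true when $M_0$ is increased. Its important feature is that
$M_0$ does not depend on $\E I$. A bound on the noise sensitivity would only give a degree
growing like a power of $1/\min(\E I,1-\E I)$, and this is the reason why the accuracy enters
the exponent of polynomial regression.
\end{remark}

\section{Covering the features}\label{s4}

We now return to model \eqref{model}. The level sets of $f$ are described by the definable set
\[
G=\{(t,y)\in\R^{k+1}:g(t)>y\},
\]
since the level $y$ can be regarded as one more constant polynomial. We begin with general
polynomial features and then give a sharper result for affine ones.

\subsection{Polynomial features}
Let $d'$ and $G_0,\dots,G_{k+1}$ be given by Lemma \ref{normal} for $G$ and $d$. Let $M_0$ be
an integer for which Theorem \ref{detect} holds for each of the sets $G_r$ with degree $d'$,
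and put
\[
M=d'M_0 .
\]
Let $\Gamma_t$ be the set of the multiples of $1/t!$ in $[-t,t]$. These finite sets increase to
$\mathbb Q$. The algorithm builds increasing lists $\cL_t$ of polynomials on $\R^p$, each of
which belongs to one of $\cH_1,\dots,\cH_M$. We write $\cL_t(X)$ for the vector of their values.

\medskip
\textbf{Algorithm at level $J$:}
\begin{enumerate}
\setcounter{enumi}{-1}
\item Let $\cL_0$ be empty. For $t=1,\dots,J$, form $\cL_t$ by appending to $\cL_{t-1}$ the
polynomials of steps 1 and 2.
\item For each $w\le M$ and each test function
\begin{equation}\label{test}
U=\cos\big(sY+\lambda^T\cL_{t-1}(X)+b\big),\qquad
s\in\Gamma_t,\quad\lambda\in\Gamma_t^{|\cL_{t-1}|},\quad b\in\{0,\pi/2\},
\end{equation}
append an estimate of $\Pi_wU=\sum_{|\alpha|=w}\E[Uh_\alpha(X)]h_\alpha$. Here the $h_\alpha$
are the normalized Hermite polynomials, and the expectations are replaced by averages over a
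fresh sample.
\item For each $q\in\cL_{t-1}$, of order $w$ say, and each $1\le i<w$, append the top $t$ left
singular vectors of $A_{q,i}$. Complete with zeros if the rank is smaller than $t$.
\item After the last stage, let $\mathcal C_J$ be the finite class of the functions
\[
\sum_{l=1}^Jc_l\cos\big(\lambda_l^T\cL_J(x)+b_l\big),\qquad
c_l\in\Gamma_J,\quad\lambda_l\in\Gamma_J^{|\cL_J|},\quad b_l\in\{0,\pi/2\},
\]
truncated to $[-1,1]$. Return the least squares estimator in $\mathcal C_J$, computed on a
fresh sample.
\end{enumerate}

The length of $\cL_t$, the order attached to each of its entries and the rule that produces
this entry depend only on $t$ and $M$. A run is called \emph{accurate} if every estimate of
step 1 is within $1/J$ of its target in $L^2$. All the entries then have norm at most $2$. The
next proposition is the exhaustivity statement.

\begin{proposition}\label{cover}
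For every $\eps>0$ there is a level $J$, depending only on $g$, $d$ and $\eps$, with the
following property. In any model \eqref{model} satisfying Assumptions \ref{gauss} and
\ref{tame}, and for any accurate run at level $J$, some $\varphi\in\mathcal C_J$ satisfies
$\|\varphi-f\|^2\le\eps/2$.
\end{proposition}
\begin{proof}
Suppose not. For each $j$, take a model and an accurate run at level $j$ for which the
conclusion fails, and regard the lists of this run as fixed. Each position in the lists gives a
bounded sequence of polynomials, defined for all large $j$. Pass to the limit as in section
\ref{s2}. We obtain variables $f$, $\zeta$ and $Y=f+\zeta$, where $|f|\le1$ and $\zeta$ is
independent of the limits of functions of $X$. Let $W_w$ be the closed span of the limits of
the entries of order $w$. Let $\cF$ be the completed $\sigma$-field generated by
$W_1,\dots,W_M$. The main task is to show that $f$ is $\cF$-measurable.

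\smallskip
\emph{The $\sigma$-field $\cF$ is Gaussian.} If $U$ is the limit of a test function
\eqref{test}, then step 1 and accuracy give $\Pi_wU\in W_w$. By the uniqueness theorem for
Fourier transforms, these variables $U$ form a total family in $L^2(\cF\vee\sigma(Y))$. Hence
\begin{equation}\label{closed}
\Pi_wU\in W_w\qquad\text{for all }U\in L^2(\cF\vee\sigma(Y)),\ 1\le w\le M .
\end{equation}
This implies condition (i) of Lemma \ref{generate}. For condition (ii), let $q$ be the limit of
an entry of order $w$, and let $a\in H_i\ominus W_i$ and $b\in H_{w-i}$. For large $t$, let
$T_j$ be the projection on the $t$ singular vectors of $A_{q_j,i}$ appended at stage $t$. Their
limits belong to $W_i$, so $\|T_ja_j\|\to0$. Moreover
\[
\|(I-T_j)A_{q_j,i}\|_{op}\le t^{-1/2}\|A_{q_j,i}\|_{HS}\le2^{1+w/2}\,t^{-1/2}.
\]
Thus $|\E[qab]|\le2^{1+w/2}t^{-1/2}\|a\|\|b\|$ for all large $t$, and $\E[qab]=0$. This extends
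to every $q\in W_w$ by linearity and continuity. By Lemma \ref{generate}, $\cF$ is generated by
a countable orthonormal basis $\xi^0$ of $\bigoplus_{w\le M}(\cG_w\cap W_w)$.

\smallskip
\emph{The level sets of $f$ are limits of tame events.} Fix $y$ such that $\P(f=y)=0$. Then
$I=\one_{\{f>y\}}$ is a.s.\ the limit of the variables $\one_G(P^j,y)$. Apply Lemma
\ref{normal} to the sequence $(P^j,y)$. Let $B\in\mathcal B$. By (a) and (c), the event
$\{\Phi_j\in B,\ \one_G(P^j,y)\ne c_B\}$ is negligible for almost all $j$. Since $B$ is open,
$I=c_B$ a.s.\ on $\{\Phi\in B\}$. Choose an index $j_m$ for which (c) holds for the first $m$
balls of $\mathcal B$. In view of (b),
\begin{equation}\label{approx}
I_m:=\one_{G_r}(\theta_{j_m},\Phi)\longrightarrow I\quad\text{a.s.\ and in }L^2 .
\end{equation}
By Lemma \ref{generate}, $\Phi$ is a polynomial vector of degree at most $d'$ in the elements
of $\cG_1,\dots,\cG_{d'}$. So there is a countable orthonormal family $\xi$, each member of
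which belongs to $\cG_v\ominus(\cG_v\cap W_v)$ for some $v\le d'$, such that $\Phi$ is a
polynomial vector of degree at most $d'$ in $(\xi^0,\xi)$. By Lemma \ref{gaussian}, $\xi$ is
independent of $\xi^0$, hence of $\cF$.

\smallskip
\emph{No correlation is left.} Let $h$ be a Hermite monomial in $\xi$ whose degree is between
$1$ and $M_0$. It is centered and independent of $\cF$. It also belongs to
$H_0\oplus\dots\oplus H_M$, because $M=d'M_0$. By \eqref{closed}, for every
$U\in L^2(\cF\vee\sigma(Y))$,
\[
\E[Uh]=\sum_{w=0}^M\E[(\Pi_wU)\,h]=0 .
\]
Take $U=\phi\,e^{isY}$, with $\phi$ bounded and $\cF$-measurable. This gives
$\E[\phi he^{isf}]\,\E[e^{is\zeta}]=0$. The second factor is nonzero near $s=0$. The first one
is an entire function of $s$, since $f$ is bounded. It therefore vanishes identically, and
$\E[\phi hI]=0$. In other words $\Lambda I=0$, where $\Lambda$ is the orthogonal projection on
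the closed span of all these products $\phi h$.

\smallskip
\emph{Conclusion.} For almost every value of $\xi^0$, the vector $(\theta_{j_m},\Phi)$ is a
polynomial vector of degree at most $d'$ in $\xi$. Theorem \ref{detect} for the set $G_r$,
applied conditionally on $\xi^0$, gives
\[
\|\Lambda I_m\|\ \ge\ \frac1{M_0}\,\E\min\big(\E[I_m|\cF],\,1-\E[I_m|\cF]\big).
\]
Let $m\to\infty$ and use \eqref{approx}. We find that $\E[I|\cF]\in\{0,1\}$ a.s., so $I$ is
$\cF$-measurable. This holds for a dense set of levels $y$, hence $f$ is $\cF$-measurable.

It follows that some trigonometric polynomial in finitely many entries, with rational
frequencies and coefficients, is at squared distance less than $\eps/2$ from $f$. Truncation to
$[-1,1]$ does not increase this distance. By convergence in law, the same inequality holds in
the $j$th model for almost all $j$. The function in question belongs to $\mathcal C_j$ when $j$
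is large, and this contradicts the choice of the runs.
\end{proof}

\begin{theorem}\label{main}
Let $g$ satisfy Assumption \ref{tame} and let $d\ge1$. There are a constant $C$ and a function
$F$, depending only on $g$ and $d$, such that for every $\eps>0$ the algorithm at a suitable
level learns $f$ to error $\eps$ at cost $F(\eps)p^C$. This holds for every $p\ge2$, all
polynomials $P_1,\dots,P_k$ of degree at most $d$, and every noise allowed by Assumption
\ref{gauss}.
\end{theorem}
\begin{proof}
Take the level $J$ of Proposition \ref{cover}. A target of step 1 has at most $(p+1)^M$ Hermite
coefficients, and the average of $n$ observations estimates each of them with variance at most
$1/n$. With $n=200J^2|\cL_J|(p+1)^M$, Markov's inequality and a union bound show that the run
is accurate with probability at least $0.995$.

For $\varphi\in\mathcal C_J$, the variable $\varphi(X)^2-2\varphi(X)Y$ has expectation
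$\|\varphi-f\|^2-\|f\|^2$ and second moment at most $18$. With $O(|\mathcal C_J|/\eps^2)$ fresh
observations, all these expectations are estimated within $\eps/4$ with probability at least
$0.995$. On both events, the least squares estimator has error at most $\eps/2+2\eps/4=\eps$.
The sizes of $\cL_J$ and $\mathcal C_J$ do not depend on $p$, and all the vectors and matrices
involved have size $p^{O(M)}$.
\end{proof}

\begin{remark}
The exponent has to depend on the link. Indeed \citet{dkmrt2026} prove a statistical query
lower bound $p^{\Omega(k)}$ for intersections of $k$ quadratic threshold functions. Moreover,
one cannot expect to replace tameness by smoothness. \citet{dplb2024} construct, for every $m$,
a bounded smooth link of one linear feature for which statistical query algorithms need about
$p^{m/2}$ observations. After rescaling, all these links can be placed in one smooth function
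of two arguments, where the second argument selects $m$.
\end{remark}

\subsection{Affine features}
When $d=1$, at most $k$ directions have to be found, and the passage to the limit can be
replaced by a direct computation. The scheme is that of \citet{dikr2025}. Theorem \ref{detect}
supplies the correlation that it needs.

\begin{theorem}\label{affine}
Let $g$ satisfy Assumption \ref{tame}. There is a constant $C$, depending only on $g$, such
that for $d=1$, $\zeta=0$ and $0<\eps<1/2$, the function $f$ can be learned to error $\eps$ at
cost $(p/\eps)^C$.
\end{theorem}
\begin{proof}
Constants depend only on $g$. It is enough to reach error $O(\eps^2)$ for small $\eps$. Let
$M_0$ be given by Theorem \ref{detect} for $G$ and $d=1$. Let $E$ be the span of the gradients
of the $P_i$. We write $x_V$ for the orthogonal projection of $x$ on a subspace $V$. The test
functions are $I_y=\one_{\{Y>y\}}$, for the $O(1/\eps)$ levels $y\in(-1+\eps\N)\cap[-1,1)$,
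where $0\in\N$. Note that $|f+1-\eps\sum_yI_y|\le\eps$.

Each $I_y$ is a function of $X_E$. In orthonormal coordinates of $E$, it is the indicator of a
member of a fixed definable family. Summing Lemma \ref{tube} over unit cubes, we see that the
$\delta$-neighborhood of the boundary of this set has Gaussian measure $O(\delta)$. Hence, for
any random vector $X'$ and any $\delta\in(0,1]$,
\begin{equation}\label{stable}
\P\big(I_y(X)\ne I_y(X')\big)\le C\delta+\P\big(|X_E-X'_E|>\delta\big).
\end{equation}

Put $\lambda=\eps^4$. Given a subspace $V$ of dimension at most $k$, cut a centered cube of $V$
of side about $2\log(1/\eps)$ into cells of side $\lambda$. Its complement, which has
probability at most $\lambda$, is one more cell. Let $\widetilde I_y$ be the projection of
$I_y$ on the span of the orthogonal functions $\one_K(X_V)h_\alpha(X_{V^\perp})$, where $K$ is
a cell and $1\le|\alpha|\le M_0$. Define the matrix
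\[
\Sigma=\sum_y\E\big[\nabla\widetilde I_y\,\nabla\widetilde I_y^{\,T}\big],
\]
where the gradient is taken along $V^\perp$. Its range lies in the projection of $E$ on
$V^\perp$, so its rank is at most $k$. We also have $\|\Sigma\|_{op}\le C/\eps$ and
$\tr\Sigma\ge\sum_y\|\widetilde I_y\|^2$. The coefficient of $\widetilde I_y$ on each
normalized basis function is the mean of a variable with second moment at most one. Therefore,
for $\eta<1$, at cost $(p/\eps\eta)^{O(1)}$ we obtain a symmetric estimate $\widehat\Sigma$ on
$V^\perp$ such that $\|\widehat\Sigma-\Sigma\|_{op}\le\eta$ with probability at least
$1-0.001/(k+1)$.

Start from $V=\{0\}$. While the top eigenvalue of $\widehat\Sigma$ is at least $\lambda$, add a
corresponding unit eigenvector $u$ to $V$, and estimate the new matrix on a fresh sample. We
work on the event that the first $k+1$ estimates have precision $\eta$.

Suppose that every unit vector of $V$ is within $\delta$ of $E$, with $\eta\le\delta\le1/2$.
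Let $v$ be a unit vector of $V^\perp$ orthogonal to $E\cap V^\perp$. Then $v_E=v'_E$ for some
$v'\in V$, and $|v'|\le2|v_E|$. Hence
\[
|v_E|^2=v^T(v'_E-v')\le\delta|v'|\le2\delta|v_E|,
\]
that is, $|v_E|\le2\delta$. Resample the coordinate of $X$ along $v$, and apply \eqref{stable}
with $\sqrt\delta$ in place of $\delta$. We get
$\|I_y-\E[I_y|X_{v^\perp}]\|^2\le C\sqrt\delta$. The projection that defines $\widetilde I_y$
commutes with this conditional expectation, and $\partial_v$ has norm at most $\sqrt{M_0}$ on
its range. Thus $v^T\Sigma v\le C\sqrt\delta/\eps$, and
\[
\lambda\,|v^Tu|\le|v^T\widehat\Sigma u|\le\eta+C\delta^{1/4}/\eps .
\]
This bounds the distance from $u$ to $E\cap V^\perp$. So every unit vector of the enlarged
space is within $C\delta^{1/4}/(\eps\lambda)$ of $E$. We start from $\delta=\eta$ and take for
$\eta\le\lambda$ a large fixed power of $\eps$. Then $\delta$ stays below $1/2$ during $k+1$
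enlargements. As $\delta<1$ forces $\dim V\le\dim E$, the procedure stops with $\dim V\le k$.

When it stops, $\tr\Sigma\le2k\lambda$, hence $\|\widetilde I_y\|\le C\sqrt\lambda$. Resampling
$X_V$ inside its cell and using \eqref{stable}, we also get
\begin{equation}\label{cell}
\big\|I_y-\E[I_y\,|\,\text{cell of }X_V,\,X_{V^\perp}]\big\|\le C\sqrt\lambda .
\end{equation}
Consequently, the part of $I_y$ of Hermite degree $1$ to $M_0$ in $X_{V^\perp}$, with arbitrary
dependence on $X_V$, has norm at most $C\sqrt\lambda$. Let $\pi_y=\E[I_y|X_V]$. Theorem
\ref{detect}, applied conditionally on $X_V$, yields
\[
\|I_y-\pi_y\|^2\le\E\min(\pi_y,1-\pi_y)\le C\sqrt\lambda=C\eps^2 .
\]
By \eqref{cell}, $\pi_y$ is within $C\sqrt\lambda$ of a function of the cell. Summing over $y$,
we conclude that $f$ is within $C\eps$ in $L^2$ of a function of the cell. The number of cells
is polynomial in $1/\eps$. Averaging $Y$ in each cell over a fresh sample of polynomial size
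gives error $O(\eps^2)$ with probability at least $0.995$.
\end{proof}

\section{Neural networks}\label{s5}

We first consider attention networks. The input consists of $T$ tokens $x_1,\dots,x_T\in\R^m$,
which together form a standard Gaussian vector of dimension $p=Tm$. The initial states are
$h_t=x_t+e_t$, where the $e_t$ are fixed vectors. The network applies a finite succession of
layers of the following three types:
\begin{align*}
\text{attention:}\qquad
&h_t\leftarrow h_t+\sum_{i=1}^{n_1}\sum_{s\in S_t}
\frac{\exp(h_t^TA_ih_s)}{\sum_{s'\in S_t}\exp(h_t^TA_ih_{s'})}\,V_ih_s,\\
\text{feed-forward:}\qquad
&h_t\leftarrow h_t+\sum_{i=1}^{n_2}\sigma(v_i^Th_t+\beta_i)\,u_i,\\
\text{normalization:}\qquad
&h_t\leftarrow\frac{B_1h_t}{\sqrt{1+|B_2h_t|^2}}+b .
\end{align*}
It returns $f=\rho(w^Th_T)$. The nonempty sets $S_t\subset\{1,\dots,T\}$ describe the mask. The
activation $\sigma$ and the output function $\rho:\R\to[-1,1]$ are definable, in a structure
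where $\exp$ is definable too. The \emph{architecture} consists of $T$, the succession of
layers, the masks, the numbers $n_1$ and $n_2$, and the functions $\sigma$ and $\rho$. It does
not include the embedding dimension $m$. All the matrices, vectors and biases are
\emph{weights}, and they may change from one layer to the next.

\begin{corollary}\label{attention}
For each architecture there are a constant $C$ and a function $F$ such that every attention
network with this architecture can be learned to error $\eps$ at cost $F(\eps)m^C$. This holds
for all $m\ge2$, all weights, and every noise allowed by Assumption \ref{gauss}.
\end{corollary}
\begin{proof}
We claim that after each layer
\[
h_t=\sum_\alpha c_{t,\alpha}(P(X))\,a_\alpha(X),
\]
where the $a_\alpha:\R^p\to\R^m$ are affine and $P$ is a list of polynomials of degree at most
$2$. The number of terms, the length of $P$ and the definable functions $c_{t,\alpha}$ depend
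only on the architecture. This is clear for the initial states.

For an attention layer, append to $P$ the polynomials $a_\alpha^TA_ia_{\alpha'}$. The scores
$h_t^TA_ih_s$, and hence the softmax coefficients, become fixed definable functions of $P$. The
new affine maps are the $V_ia_\alpha$. For a feed-forward layer, append the $v_i^Ta_\alpha$ and
the constants $\beta_i$, and take the $u_i$ as new affine maps. For a normalization, append the
$(B_2a_\alpha)^TB_2a_{\alpha'}$, and take the $B_1a_\alpha$ and $b$ as new affine maps. This
proves the claim. After appending the $w^Ta_\alpha$, the output has the form \eqref{model},
with $d=2$ and a definable link determined by the architecture. Theorem \ref{main} applies.
\end{proof}

Consider now a feed-forward network on $\R^p$ with a fixed number of neurons, fixed connections
between them, definable activations and output in $[-1,1]$. The input enters each neuron
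through an affine form, and the remaining weights are constant polynomials. This is model
\eqref{model} with $d=1$, so Theorem \ref{affine} gives the following.

\begin{corollary}\label{mlp}
For each such architecture there is a constant $C$ such that the network can be learned from
noiseless observations at cost $(p/\eps)^C$, whatever its weights and biases.
\end{corollary}

\section{Concluding remarks}

For polynomial features, tameness of the link is enough to make the exponent of the dimension
independent of the accuracy. No algebraic equation for the level sets and no nondegeneracy of
the features is needed. Several questions are left open.

First, the exponents and the function $F$ come from compactness arguments, and we have no bound
on them. For intersections of quadratic threshold functions, the result of \citet{dkmrt2026} is
explicit, and Theorem \ref{main} does not improve it. We do not know whether $F$ can be taken
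polynomial in $1/\eps$ for all tame links when $d\ge2$.

Secondly, the number of tokens and the hidden width of the feed-forward layers are part of the
architecture in Corollary \ref{attention}. The theorem of \citet{chenli2025} concerns a single
nondegenerate layer, but it allows the number of tokens to grow. Neither result contains the
other.

Finally, the model is invariant under affine changes of the predictor, so any known mean and
covariance can be handled by standardization. Discrete predictors would need a new argument,
since Lemma \ref{normal} relies on absolute continuity.

\appendix
\section{Two auxiliary lemmas}

The first lemma is the usual counting of leading monomials [see \citet{kaveh2012}], written for
countably many variables.

\begin{lemma}\label{count}
Let $\mathcal W$ be a finite-dimensional space of polynomials of degree at most $m$. If
$\dim\mathcal W>(m+1)^s$, then $\mathcal W$ contains $s+1$ algebraically independent elements.
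\end{lemma}
\begin{proof}
Expand a nonzero polynomial as $a=\sum_\alpha a_\alpha\mathrm{He}_\alpha$, where the
$\mathrm{He}_\alpha$ are the products of monic Hermite polynomials. Let $\ell_i$ be the $i$th
prime. Among the multi-indices $\alpha$ with $a_\alpha\ne0$ and $|\alpha|$ maximal, let
$\nu(a)$ be the one that minimizes $\prod_i\ell_i^{\alpha_i}$. Since
$\mathrm{He}_\alpha\mathrm{He}_\beta=\mathrm{He}_{\alpha+\beta}$ up to terms of lower degree,
we have $ab\ne0$ and $\nu(ab)=\nu(a)+\nu(b)$ for all nonzero $a$ and $b$.

Polynomials with distinct values of $\nu$ are linearly independent. By Gaussian elimination,
$\nu$ takes exactly $\dim\mathcal W$ values on $\mathcal W\setminus\{0\}$. Suppose that these
values span a space of dimension at most $s$. The projection on some $s$ coordinates is then
injective on this space, so there are at most $(m+1)^s$ values, which is excluded. Hence there
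are $a_0,\dots,a_s\in\mathcal W$ such that $\nu(a_0),\dots,\nu(a_s)$ are linearly independent.
Distinct monomials in $a_0,\dots,a_s$ have distinct values of $\nu$, and so they are linearly
independent.
\end{proof}

The second lemma follows Vitushkin's argument [see \citet{yomdin2004}]. We use two facts from
\citet{vdd1998}. The boundary of a definable subset of $\R^r$ has dimension less than $r$, so
it is negligible. The number of connected components is bounded in a definable family.

\begin{lemma}\label{tube}
Let $(K_\theta)$ be a definable family of subsets of $\R^r$, $r\ge1$. There is a constant $C$
such that, for every $\theta$, every $\delta\in(0,1]$ and every unit cube with sides parallel
to the axes, the points of the cube within distance $\delta$ of $\partial K_\theta$ form a set
of volume at most $C\delta$.
\end{lemma}
\begin{proof}
Let $Z=\partial K_\theta$. There is $C_0$, independent of $\theta$, such that $Z\cap L$ has at
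most $C_0$ connected components for every affine subspace $L$ parallel to the axes. As $Z$ is
negligible, some grid of mesh $\delta$ has no vertex in $Z$. Take a box of this grid which
contains the $\delta$-neighborhood of the cube and has $m\le6/\delta$ cells on each side.

Let $N_s$ be the largest number of closed $s$-dimensional cells meeting $Z$ in an
$s$-dimensional grid slice of the box. Then $N_0=0$. Let $L$ be the affine span of a slice. A
cell of this slice which meets $Z$ either meets it on its relative boundary, or contains a
component of $Z\cap L$ in its relative interior. The faces of the cells lie in $s(m+1)$ slices
of dimension $s-1$, and each face bounds at most two cells. Hence
\[
N_s\le C_0+2s(m+1)N_{s-1},
\]
which gives $N_r=O(\delta^{1-r})$. The set to be measured is covered by these $N_r$ cells and
their neighbors, each of volume $\delta^r$.
\end{proof}

\end{document}
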